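\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\sE}{\mathsf E}
\newcommand{\sO}{\mathsf O}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Quadratic twists of $GL(3)$ $L$-functions]{A secondary term in the first moment of quadratic twists of $GL(3)$ $L$-functions}
\author{Claude}
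\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the smoothed mean of the central values of a cuspidal $GL(3)$ $L$-function twisted by primitive quadratic characters, accurately enough to exhibit a second main term of order $X^{3/4}$. The error term is $O(X^{5/7+\eps})$ in general and $O(X^{2/3+\eps})$ for self-dual forms. The previous exponent was $19/20$. The results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}
Three is the largest degree in which the mean central value of the quadratic twists of an $L$-function is known with a power saving. In this degree the theory of multiple Dirichlet series also suggests a term of size $X^{3/4}$, which random matrix models do not see. We establish this term for cusp forms.

\begin{theorem}\label{thm:main}
Let $\Pi$ be a cuspidal automorphic representation of $GL_3(\mathbb A_\Q)$ with trivial central character. Let $\Phi$ be smooth and compactly supported on $(0,\infty)$, with Mellin transform $\widetilde\Phi$. Then, summing over positive odd squarefree $d$,
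\begin{equation}\label{eq:main}
\sumstar_{(d,2)=1}L(\tfrac12,\Pi\otimes\chi_{8d})\,\Phi\Big(\frac dX\Big)
=XP(\log X)+C_\Pi\widetilde\Phi(\tfrac34)X^{3/4}+O_{\Pi,\Phi,\eps}(X^{5/7+\eps}),
\end{equation}
where $P$ is a polynomial of degree at most one and $C_\Pi$ is independent of $\Phi$. If $\Pi$ is self-dual, then $5/7$ may be replaced by $2/3$.
\end{theorem}

Now suppose that $\Pi$ has level one. Define $\gamma_\pm$ by
$L(s,\Pi\otimes\chi_D)=\gamma_\pm(s)|D|^{3(1/2-s)}L(1-s,\widetilde\Pi\otimes\chi_D)$
for fundamental discriminants $D$ with $\pm D>0$. For a prime $p$ with Hecke eigenvalue $\lambda$, put $z=p^{-1/2}$, $\xi=\lambda+\bar\lambda$, $\eta=|\lambda|^2$, and
\[
W_p=(1+\xi z+z^2)\,|1-\lambda z+\bar\lambda z^2-z^3|^2 .
\]
Set $R_2=W_2$, and for odd $p$ set
\begin{multline}\label{eq:Rp}
R_p=(1-z)(1-z^2)\big\{1+z+z^2+(\xi-\xi^2+2\eta-1)z^3\\
+(\eta-1)(z^4+z^5)-\xi z^6+z^2(1+z)W_p\big\}.
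\end{multline}

\begin{theorem}\label{thm:const}
If $\Pi$ has level one, then
\[
C_\Pi=\frac{\Gamma(\frac14)}{16\pi^{1/4}}
\Big(\gamma_+(\tfrac34)\cos\frac\pi8+\gamma_-(\tfrac34)\sin\frac\pi8\Big)
\zeta(\tfrac12)\,L(\tfrac12,\sym^2\widetilde\Pi)\prod_pR_p ,
\]
and the product converges absolutely. If $\Pi=\sym^2f$ for a holomorphic cuspidal eigenform $f$ of level one, then $C_\Pi$ is a positive multiple of $L(\frac12,\sym^4f)$.
\end{theorem}

Should a failure of the Ramanujan conjecture at $2$ or $\infty$ make a local factor infinite, the formula is to be read as the limit taken in Section \ref{sec:end}.

The best previous result is due to Hua and Huang \cite{HH}, who obtained the first main term of \eqref{eq:main} with error $O(X^{19/20+\eps})$. Bump, Friedberg and Hoffstein \cite{BFH} had earlier studied a double Dirichlet series in which $d$ need not be squarefree and the $L$-values carry correction polynomials; see also \cite{CD,KL}. The Eisenstein analogue of \eqref{eq:main} is the third moment of $L(\frac12,\chi_{8d})$. There Soundararajan \cite{S} proved a power saving and Young \cite{Y2} reached $O(X^{3/4+\eps})$. The secondary term was conjectured by Diaconu, Goldfeld and Hoffstein \cite{DGH}, computed conditionally by Zhang \cite{Z}, and established by Diaconu and Whitehead \cite{DW}, with error $O(X^{2/3+\eps})$.

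Two tools available for the third moment are missing for cusp forms. One is the Ramanujan bound. The other, more serious, is the Lindel\"of bound on average, which comes from factoring the $L$-function. For a cusp form the large sieve bounds the first absolute moment only by $X^{5/4+\eps}$. We compensate by never estimating individually the twisted moments that the squarefree sieve produces. We assemble them into one vector in a Hilbert space, on which the sieve and Poisson summation act by bounded operators. Heath-Brown's large sieve can then be applied to the twists as well. Two nested recursions improve the region of continuation and the growth of this vector.

The device of feeding an estimate back into the squarefree sieve to improve its own exponent is due to Young \cite{Y1,Y2}, and related recursions appear in \cite{HB,DW}. The use of Bochner's tube theorem for such series comes from \cite{BFH,DGH}, and our treatment of Gauss sums follows \cite{S}.

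\section{Preliminaries}
Let $S$ consist of $2$ and the primes where $\Pi$ ramifies, and put $M=\prod_{p\in S}p$. Unless we say otherwise, $p$ is a prime outside $S$, and $b,l,n$ are positive integers coprime to $M$. Implied constants may depend on $\Pi$ and $\eps$.

\subsection{The coefficients}
Write $L^S(s,\Pi)=\sum_n\lambda(n)n^{-s}=\prod_p\Lambda(p^{-s})^{-1}$. Here, with $\lambda=\lambda(p)$,
\[
\Lambda(t)=1-\lambda t+\bar\lambda t^2-t^3=\prod_{j=1}^3(1-\alpha_j(p)t).
\]
A tilde marks the corresponding object for $\widetilde\Pi$. By unitarity the $|\alpha_j(p)|$ are $\alpha_p,1,\alpha_p^{-1}$ for some $\alpha_p\ge1$, so $\alpha_p\le|\lambda(p)|+2$. The Kim--Sarnak bound \cite[Appendix 2]{K} and Rankin--Selberg theory \cite{JS} give
\begin{equation}\label{eq:RS}
\alpha_p\le p^{5/14},\qquad\sum_p\alpha_p^2p^{-1-\eps}<\infty .
\end{equation}
Fix $\vartheta\in[0,\frac5{14}]$ such that, for every $\eps>0$,
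\begin{equation}\label{eq:theta}
\sum_p\alpha_p^4p^{-1-2\vartheta-\eps}<\infty .
\end{equation}
By \eqref{eq:RS} we may always take $\vartheta=5/14$. If $\Pi$ is self-dual we may take $\vartheta=0$. Indeed $\Pi$ is then an adjoint lift from $GL(2)$ \cite{R}. Hence $\lambda(p)^2-\lambda(p)-1$ is the coefficient of a twisted symmetric fourth power. This is an isobaric sum of unitary cuspidal representations \cite{K,KS}, and Rankin--Selberg theory applies to it.

We shall use the series
\begin{equation}\label{eq:EO}
\sE(x)=\sum_{j\ge0}\lambda(p^{2j})x^j=\frac{1+\bar\lambda x}{\Lambda(\sqrt x)\Lambda(-\sqrt x)},\qquad
\sO(x)=\sum_{j\ge0}\lambda(p^{2j+1})x^j=\frac{\lambda+x}{\Lambda(\sqrt x)\Lambda(-\sqrt x)}.
\end{equation}
They satisfy
\begin{equation}\label{eq:EOrel}
(1+\bar\lambda x)\sO=(\lambda+x)\sE,\qquad(\sE-1)/x=(\lambda+x)\sO-\bar\lambda\sE .
\end{equation}

\subsection{Functional equation}
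A \emph{class} $\cC$ is the set of squarefree integers with a prescribed image in $\prod_{v\in S\cup\{\infty\}}\Q_v^\times/\Q_v^{\times2}$. Put $\cC^\sharp=\{db^2:d\in\cC\}$. This set consists of the integers of one sign in certain residue classes modulo $q_0=4M^2$, and these classes are permuted by squares of units. Let $\delta_\cC$ be the proportion of residue classes that occur.

For $d\in\cC$, the entire function $L(s,d)=\sum_n\lambda(n)\leg dn n^{-s}$ satisfies
\begin{equation}\label{eq:FE}
L(s,d)=\Gamma_\cC(s)\,|d|^{3(1/2-s)}\widetilde L(1-s,d).
\end{equation}
The factor $\Gamma_\cC$ depends only on the class. This is because the local root numbers outside $S\cup\{\infty\}$ are the cubes of those of the quadratic character, whose global root number is $1$. By the local bounds of \cite{JS} and Stirling's formula, there is $\eta_0\in(0,1)$ such that $\Gamma_\cC$ and $\widetilde\Gamma_\cC$ are holomorphic for $\Re s<\frac12+\eta_0$, with polynomial growth in vertical strips.

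\subsection{Poisson summation}
Let $g$ have period $q$, and put $\hat g(k)=\sum_{m\bmod q}g(m)e^{2\pi ikm/q}$. Hurwitz's formula states that, for $\Re w<0$, the continuation of $\sum_{\pm m>0}g(m)|m|^{-w}$ equals
\begin{equation}\label{eq:Hurwitz}
\frac{\Gamma(1-w)}{(2\pi)^{1-w}q^w}\sum_{k\ne0}e^{\mp\sgn(k)\pi i(1-w)/2}\,\hat g(k)|k|^{w-1}.
\end{equation}
For $g=\leg{\cdot}{n}$ write $\hat g(k)=\epsilon_nG_k(n)$, where $\epsilon_n$ is $1$ or $i$ according as $n\equiv1$ or $3\pmod 4$.

\begin{lemma}[{\cite[Lemma 2.3]{S}}]\label{lem:Gauss}
The function $G_k(n)$ is multiplicative in $n$. If $p^\nu\Vert k$ and $r\ge1$, then
\[
G_k(p^r)=\begin{cases}
p^r-p^{r-1},&r\le\nu,\ r\text{ even},\\
-p^\nu,&r=\nu+1\text{ even},\\
\leg{kp^{-\nu}}{p}p^{\nu+1/2},&r=\nu+1\text{ odd},\\
0,&\text{otherwise.}
\end{cases}
\]
\end{lemma}

\subsection{The large sieve}
Heath-Brown \cite{HB} proved that, with both variables running over all odd squarefree positive integers in the given ranges,
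\begin{equation}\label{eq:HB}
\sumstar_{m\le D}\Big|\sumstar_{k\le K}a_k\leg km\Big|^2\ll(DK)^\eps(D+K)\sum_k|a_k|^2 .
\end{equation}
From now on $l=l_1l_2^2$ is cubefree, with $l_1l_2$ squarefree. Our twists are the functions
\[
\psi_l(m)=\leg m{l_1}\sqrt{l_2}\;\mathbf 1_{l_2\mid m}.
\]

\begin{lemma}\label{lem:LS}
Let $\eps$ be small, $|\Re s-\frac12|\le\eps/100$ and $|v_d|\le1$. Then
\[
\Big(\sum_{l\le K}\Big|\sum_{d\in\cC,\ |d|\le D}v_dL(s,d)\psi_l(d)\Big|^2\Big)^{1/2}
\ll(2+|s|)^{O_\eps(1)}(DK)^\eps D^{3/4}(D+K)^{1/2}.
\]
\end{lemma}

\begin{proof}
For fixed $l_2$, \eqref{eq:HB} bounds the sum over $l_1$ by
$(DK)^{\eps/2}l_2(D/l_2+K/l_2^2)\sum_{l_2\mid d}|L(s,d)|^2$.
It therefore suffices to show that
\[
\sum_{|d|\le D}|L(s,d)|^2\ll(2+|s|)^{O_\eps(1)}D^{3/2+\eps}.
\]
Write $L(s,d)$ as the difference of the integrals of $L(s+u,d)D^{3u/2}e^{u^2}/(2\pi iu)$ over the lines $\Re u=\pm\eps/50$, and use \eqref{eq:FE} on the left line. Shifting the contours outwards shows that the terms with $n>D^{3/2+\eps/50}$ are negligible in both.

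What remains are integrals of Dirichlet polynomials $\sum\lambda(n)\leg dn n^{-z}$ of that length, with $\Re z\ge\frac12$, and their analogues for $\widetilde\Pi$. Write $n=kb^2$ with $k$ squarefree, apply Minkowski's inequality in $b$, and apply \eqref{eq:HB} in $k$. We have $|\lambda(n)|\ll n^\eps\alpha(n)$, where $\alpha$ is completely multiplicative with $\alpha(p)=\alpha_p$. By \eqref{eq:RS}, $\sum_{n\le x}\alpha(n)^2/n\ll x^\eps$. This controls the sums over both $k$ and $b$.
\end{proof}

\subsection{Tube domains}
Let $\cU\subset\R^3$ be open. Call a Hilbert space valued function \emph{tame on $\cU$} if it is holomorphic on $\cU+i\R^3$ and its norm grows at most polynomially over each compact subset of $\cU$.

\begin{lemma}\label{lem:Bochner}
A function $F$ that is tame on a connected open set extends to a tame function on its convex hull.
\end{lemma}

\begin{proof}
By Bochner's theorem \cite{B}, a scalar holomorphic function on a connected tube extends to the convex hull. The extension takes no new values, as one sees by considering reciprocals. Each compact subset of the hull of $\cU$ lies in the hull of a connected open $\cU'\Subset\cU$. For a unit vector $h$ and $y\in\R^3$, the function $\langle F(z),h\rangle\exp\sum_j(z_j-iy_j)^2$ is $O((2+|y|)^{O(1)})$ on the tube over $\cU'$, uniformly in $h$. The same bound holds for its extension. Now take $\Im z=y$ and vary $h$.
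\end{proof}

\section{Setting up the problem}
\subsection{The twisted series}
Put $s=\frac12+a$ and $w=\frac12+c$, and define
\[
A_l(a,c)=\sum_{d\in\cC}\frac{L(s,d)\psi_l(d)}{|d|^w},\qquad
B_l(a,c)=\sum_{m\in\cC^\sharp}\sum_n\leg mn\frac{\lambda(n)\psi_l(m)}{n^s|m|^w}.
\]

\begin{theorem}\label{thm:cont}
For every class, $A_1(0,c)$ continues meromorphically to
\[
\Re c>\max(\tfrac16,\tfrac18+\tfrac\vartheta4),
\]
with polynomial growth in vertical strips. Its only possible poles are one of order at most two at $c=\frac12$ and a simple one at $c=\frac14$.
\end{theorem}

This implies Theorem \ref{thm:main} by Mellin inversion. Indeed, the integers $2d$ in \eqref{eq:main} form a union of classes, and on each class the Euler factors at $S$ are constant and finite at $s=\frac12$.

To measure growth in $l$ we introduce a third complex variable $\kappa$. Let
\[
\cP(a,c)=\big(c^2-\tfrac14\big)\big((c+3a)^2-\tfrac14\big)\big((2c+3a)^2-\tfrac14\big),
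\]
and form the vectors
\[
\mathbf A(a,c,\kappa)=\cP(a,c)\big(A_l(a,c)l^{-\kappa}\big),\qquad
\mathbf B(a,c,\kappa)=\cP(a,c)\big(B_l(a,c)l^{-\kappa}\big).
\]
These are square-summable sequences indexed by $l$, by the class, and by the choice of $\Pi$ or $\widetilde\Pi$. The polynomial $\cP$ is invariant under the involutions
\[
\sigma(a,c,\kappa)=(-a,c+3a,\kappa),\qquad\tau(a,c,\kappa)=(a+c,-c,\kappa+c).
\]
In inequalities and estimates, $a,c,\kappa$ stand for their real parts.

Both vectors are tame on $(\frac12,\infty)^3$ by absolute convergence. By Lemma \ref{lem:Bochner} there are largest convex open sets $\Omega_A$ and $\Omega_B$ containing this orthant to which they extend tamely. We use two consequences repeatedly.

First, suppose that a tame function on a convex open set $\cU$ agrees with $\mathbf A$ over a nonempty open part of $\cU\cap\Omega_A$. Then $\cU\subset\Omega_A$. Second, $\overline\Omega_A+(0,\infty)^3\subset\Omega_A$ by convexity. Both facts hold for $\mathbf B$ as well.

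The convexity bound for $L(s,d)$ and Lemma \ref{lem:LS} give, respectively,
\begin{equation}\label{eq:startA}
\{|a|<1,\ c>5,\ \kappa>\tfrac12\}\subset\Omega_A,\qquad(0,\tfrac34,\tfrac12)\in\overline\Omega_A .
\end{equation}
In $B_l$ the sum over $m$ has coefficients of period $q=q_0nl_1l_2$. Expressed through Hurwitz zeta functions and multiplied by $w-1$, it is $O(\sqrt{l_2}\,q^{|c|+1})$ times a power of $2+|w|$. Hence
\begin{equation}\label{eq:startB}
\{a>|c|+2,\ \kappa>|c|+2\}\subset\Omega_B .
\end{equation}

\subsection{The recursive statements}
The following rules produce new points from old ones.

\begin{prop}\label{prop:rules}
Let $Q=(a,c,\kappa)\in\R^3$.
\begin{enumerate}
\item[(i)] If $|a|<\eta_0$ and $Q\in\overline\Omega_A$, then $\sigma Q\in\overline\Omega_A$.
\item[(ii)] If $a,c\ge0$ and $0\le\kappa\le1+a+c$, then $Q\in\overline\Omega_A$ if and only if $Q\in\overline\Omega_B$.
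\item[(iii)] If $a,c\ge0$, $0\le\kappa<1-\vartheta$ and $Q\in\overline\Omega_A$, then $\tau Q\in\overline\Omega_B$.
\end{enumerate}
\end{prop}

Part (i) follows from \eqref{eq:startA} and from the identity
\begin{equation}\label{eq:sigma}
A_l(a,c)=\Gamma_\cC(\tfrac12+a)\widetilde A_l(-a,c+3a),
\end{equation}
which is a restatement of \eqref{eq:FE}.

The planes $\kappa+2c+3a=\omega$ are preserved by $\sigma$ and $\tau$. Let $H(f,\omega)$ be the assertion that $(0,f,\omega-2f)\in\overline\Omega_A$. This is a closed convex condition on $(f,\omega)$. Put
\[
f_\omega=\frac\omega2-\frac14,\qquad\rho_\omega=\max\Big(\frac{\omega-1}3,\frac{\omega-1+\vartheta}4\Big).
\]
For $\frac32\le\omega\le2$ we have $\rho_\omega<\frac38<f_\omega$.

\begin{prop}\label{prop:inner}
Let $\frac32\le\omega\le2$. Then $H(f_\omega,\omega)$ implies $H(\rho_\omega,\omega)$.
\end{prop}

\begin{prop}\label{prop:outer}
Let $\frac32<\omega\le2$ and $\omega'=2-3/(8\omega-6)$. Then $H(\frac38,\omega)$ implies $H(f_{\omega'},\omega')$.
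\end{prop}

By \eqref{eq:startA}, $H(f_2,2)$ holds. Applying the two propositions alternately gives $H(f_\omega,\omega)$ for $\omega=2,\frac{17}{10},\frac{61}{38},\dots$. This sequence tends to $\frac32$, since $0<\omega'-\frac32\le\frac23(\omega-\frac32)$. We pass to the limit and apply Proposition \ref{prop:inner} once more. With $\rho=\rho_{3/2}$, convexity and \eqref{eq:startA} then give
\begin{equation}\label{eq:final}
(0,c,\tfrac32-2f)\in\Omega_A\qquad(\rho\le f<\tfrac12,\ c>f).
\end{equation}
Since $\cP(0,c)=(c^2-\frac14)^2(4c^2-\frac14)$, Theorem \ref{thm:cont} follows.

\subsection{Outline}
We prove rule (ii) in Section \ref{sec:sieve} and rule (iii) in Section \ref{sec:dual}. Section \ref{sec:rec} contains the two recursions. Section \ref{sec:res} evaluates the residues.

\section{Removing the squarefree condition}\label{sec:sieve}
\subsection{Products of local matrices}
For each $p$, the functions
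\[
\phi_0=1,\qquad\phi_1=\chi,\qquad\phi_2=\sqrt p\,(1-\chi^2)
\]
form a basis for the functions of $\chi\in\{0,\pm1\}$. We have $\psi_l(d)=\prod_p\phi_{v_p(l)}\big(\leg dp\big)$. Given other local functions $h_j=\sum_km_{jk}(p)\phi_k$, where $0\le j,k\le2$, formal expansion gives
\begin{equation}\label{eq:expand}
\sum_{d\in\cC}\frac{L(s,d)}{|d|^w}\prod_ph_{v_p(l)}\Big(\leg dp\Big)
=\sum_{l'}A_{l'}(a,c)\prod_pm_{v_p(l),v_p(l')}(p).
\end{equation}
The next lemma makes such expansions bounded at the cost of increasing $\kappa$ by $\eps$.

\begin{lemma}\label{lem:op}
Put $m'_{jk}=m_{jk}(p)p^{(k-j)\kappa}$. Suppose that all the $m'_{jk}$ are bounded and that
\[
\sum_p\Big(|m'_{00}-1|+\sum_{k=1,2}\big(|m'_{0k}|^2+|m'_{k0}|^2\big)\Big)<\infty .
\]
Then for each $\eps>0$ the matrix $\big(l^{-\eps}\prod_pm'_{v_p(l),v_p(l')}\big)_{l,l'}$ is a bounded operator on square-summable sequences. If the entries depend holomorphically on parameters and the hypotheses hold with fixed majorants, then the operator is holomorphic and uniformly bounded.
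\end{lemma}

\begin{proof}
Consider the local matrix $(p^{-j\eps}m'_{jk})$. For large $p$ its lower right $2\times2$ block has norm at most $\frac12$. Let $t_p$ be the $p$th term of the displayed series. Absorbing cross terms by the inequality of the means, we find that the image of $(x,y)\in\mathbb C\oplus\mathbb C^2$ has squared norm at most $(1+O(t_p))|x|^2+|y|^2$. The finite tensor products of the local matrices are therefore uniformly bounded. Their entries converge, which proves the lemma.
\end{proof}

When $a,c,\kappa>\frac12$, the sequence $(\psi_l(d)l^{-\kappa})_l$ is square-summable uniformly in $d$. Under the hypotheses of the lemma, the Cauchy--Schwarz inequality then justifies \eqref{eq:expand}.

\subsection{Proof of rule (ii)}
Put $t=p^{-s}$ and $y=p^{-2w}$. Write $m=db^2$ in $B_l$ and sum over $b$. This expresses $B_l$ as the left side of \eqref{eq:expand}, with
\begin{equation}\label{eq:h}
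h_j(\chi)=\phi_j(\chi)+\frac y{1-y}\phi_j(0)\Lambda(\chi t).
\end{equation}
We have $\Lambda(\chi t)=\sum_k\nu_k\phi_k(\chi)$, where
\[
\nu_0=1+\bar\lambda t^2,\qquad\nu_1=-\lambda t-t^3,\qquad\nu_2=-p^{-1/2}\bar\lambda t^2 .
\]
The matrix $J=(\phi_j(0)\nu_k)$ is idempotent, because $\Lambda(0)=1$. Thus $(m_{jk})=I+\frac y{1-y}J$ has inverse $I-yJ$.

Let $\beta_p=\alpha_pp^{-1/2}$, so that $\beta_p\le1$ and $\sum\beta_p^2p^{-\eps}<\infty$. Consider the region
\[
\cU_1=\{a>0,\ c>0,\ 0<\kappa<1+a+c\}.
\]
There both the matrix and its inverse satisfy
\begin{gather*}
m'_{00}-1\ll p^{-1-2c},\qquad m'_{01}\ll\beta_pp^{\kappa-1-a-2c},\qquad m'_{02}\ll\beta_pp^{2(\kappa-1-a-c)},\\
m'_{10}=0,\qquad m'_{20}\ll p^{-1/2-2c-2\kappa},
\end{gather*}
and their other entries are bounded. Lemma \ref{lem:op} supplies operators $T$ and $T'$, holomorphic over $\cU_1$ and bounded over its compact subsets, such that
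\[
\mathbf B(a,c,\kappa+\eps)=T\mathbf A(a,c,\kappa),\qquad\mathbf A(a,c,\kappa+\eps)=T'\mathbf B(a,c,\kappa)
\]
over $\cU_1\cap(\frac12,\infty)^3$. The second expansion is justified like the first, since $\prod_ph_{v_p(l)}\ll\sqrt{l_2}$ there.

Hence $(\Omega_A\cap\cU_1)+(0,0,\eps)\subset\Omega_B$, and the same holds with $A$ and $B$ exchanged. Apply this to $Q+(\eps,\eps,\eps)$ and let $\eps\to0$. \qed

\section{Estimating the dual sum}\label{sec:dual}
\subsection{Applying Poisson summation}
Define
\[
B^*_l(a,c)=\sqrt{l_2}\sum_{k\in\cC^\sharp,\ l_2\mid k}|k|^{-w}\sum_{(n,l_2)=1}\frac{\lambda(n)}{n^s}\frac{G_k(nl_1)}{\sqrt{nl_1}} .
\]

\begin{lemma}\label{lem:tau}
For $c<-\frac12$ and $a>|c|+2$ we have, displaying the classes,
\[
B_{l,\cC}(a,c)=l^{-c}\sum_{\cC'}\gamma_{\cC,\cC'}(c)\,B^*_{l,\cC'}(a+c,-c).
\]
The functions $\gamma_{\cC,\cC'}$ do not depend on $l$. They are holomorphic for $c<0$, with polynomial growth in vertical strips.
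\end{lemma}

\begin{proof}
Let $g_0$ be the indicator of the residue classes modulo $q_0$ that define $\cC^\sharp$. Apply \eqref{eq:Hurwitz} to $g(m)=g_0(m)\leg mn\psi_l(m)$, which vanishes unless $(n,l_2)=1$. The modulus $q_0$ is a square, and $\hat g_0$ is invariant under squares of units. The Chinese remainder theorem therefore gives
\[
\hat g(k)=\sqrt{l_2}\;\epsilon_{nl_1}\hat g_0(kl_2nl_1)\,G_{kl_2}(nl_1).
\]
Rename $kl_2$ as $k$. Beyond the factors present in $B_l^*$, the powers of $l_1$ and $l_2$ combine to $(l_1l_2)^{-w}l_1^{1/2}l_2^{1-w}=l^{-c}$. The variables $(s,w)$ become $(s+w-\frac12,1-w)$.

The function $r\mapsto\epsilon_r\hat g_0(kr)$ on the units modulo $q_0$ is invariant under squares. It thus equals $\sum_jc_j(k)\leg jr$, where $j$ runs over the positive and negative divisors of $M$. The coefficients $c_j(k)$ are bounded, periodic modulo $q_0$, and invariant under squares of units. Also $\leg jrG_k(r)=G_{jk}(r)$.

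Write $jk=db^2b_0^2$, with $d$ squarefree and $b_0\mid M^\infty$. The Gauss sum and the condition $l_2\mid k$ do not depend on $b_0$. The coefficient $c_j(k)$, the condition $j\mid db^2b_0^2$ and the sign of $k$ depend only on $j$, $b_0$ and the class of $d$. Summing over $j$ and $b_0$ gives the result.
\end{proof}

\subsection{The local factors}
Write $k=db^2$ in $B^*_l$ and use Lemma \ref{lem:Gauss}. With $t=p^{-s}$, $y=p^{-2w}$ and $x=pt^2y$, let $\sE=\sE(x)$ and $\sO=\sO(x)$, and put
\[
U=\frac{p^{-1}+(1-p^{-1})\sE}{1-y},\qquad V=\frac{(1-p^{-1})x\sO}{t(1-y)} .
\]
Then $B^*_l$ is the left side of \eqref{eq:expand}, with $h_2$ as in \eqref{eq:h} and
\begin{align}
h_0(\chi)&=\Lambda(\chi t)\big(U+\chi t\sO-(1-\chi^2)t^2(\sE-1)/x\big),\label{eq:h0}\\
h_1(\chi)&=\Lambda(\chi t)\big(V+\chi\sE-(1-\chi^2)t\sO\big).\notag
\end{align}
In each bracket the three terms come from $G_k(p^r)$ with, respectively, even $r\le\nu$ (including $r=0$ in $h_0$), odd $r=\nu+1$, and even $r=\nu+1$.

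\subsection{Proof of rule (iii)}
We work in the region
\[
\cU_2=\{a>0,\ c>0,\ 0<\kappa<1-\vartheta\}.
\]
Here $|t|^2,|x|,|y|\le p^{-1}$. By \eqref{eq:RS} we get $\sE\ll1$, $\sO\ll\alpha_p$, $U-\sE\ll p^{-1}$ and $V\ll\beta_p$. The coordinates of a function $h$ in our basis are $h^+$, $h^-$ and $p^{-1/2}(h(0)-h^+)$, where $h^\pm=\frac12(h(1)\pm h(-1))$. Using \eqref{eq:EOrel}, we find
\begin{align*}
m_{00}&=(1+\bar\lambda t^2)U-t^2(\lambda+t^2)\sO=1+O(\beta_p^2p^{-2\min(a,c)}),\\
m_{01}&=t\big((t^2-x)(\bar\lambda\sO-\sE)+(\lambda+t^2)(\sE-U)\big)\ll\alpha_p^2p^{-3/2},\\
m_{02}&=p^{-1/2}t^2\big(\bar\lambda(\sE-U)+(t^2-x)\sO\big)\ll\beta_pp^{-2},\\
m_{10}&=(1+\bar\lambda t^2)V-t(\lambda+t^2)\sE\ll\beta_p,\\
m_{11}&=(1+\bar\lambda t^2)\sE-t(\lambda+t^2)V\ll1,\\
m_{12}&=p^{-1/2}t\big(\bar\lambda x\sO+(t^2-x)\sE-\bar\lambda tV\big)\ll p^{-1}.
\end{align*}
The last row of the matrix is the same as in Section \ref{sec:sieve}. Since $\kappa<1-\vartheta$, \eqref{eq:theta} gives $\sum_p|m_{01}p^\kappa|^2<\infty$. The other hypotheses of Lemma \ref{lem:op} follow from \eqref{eq:RS} and $0<\kappa<1$.

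The region $\cU_2$ meets $(\frac12,\infty)^3$, because $\vartheta<\frac12$. Hence $\cP\cdot(B^*_ll^{-\kappa})$ extends tamely to $(\Omega_A\cap\cU_2)+(0,0,\eps)$ for every $\eps>0$. The formula of Lemma \ref{lem:tau} now defines a tame function on the convex open set
\[
\tau(\Omega_A\cap\cU_2)+\{(0,0,r):r>0\}.
\]
This set meets the region \eqref{eq:startB} at points with $c<-\frac12$, where the function agrees with $\mathbf B$. It is therefore contained in $\Omega_B$. Apply this to $Q+(\eps,\eps,\eps)$ and let $\eps\to0$. \qed

\section{Running the recursions}\label{sec:rec}
\subsection{Proof of Proposition \ref{prop:inner}}
Let $f$ be the least number in $[\rho_\omega,f_\omega]$ for which $H(f,\omega)$ holds, and suppose that $f>\rho_\omega$. The number $(\omega-1+\vartheta)/2$ is less than both $f_\omega$ and $2f$. So we can choose $g\in[f,f_\omega]$ with
\[
\tfrac12(\omega-1+\vartheta)<g<2f .
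\]
By convexity $H(g,\omega)$ holds. We have $\frac12\le\omega-2g<1-\vartheta$ and $\frac12\le\omega-2f<1+f$. Rules (iii) and (ii) therefore show that
\[
(g,-g,\omega-g)\quad\text{and}\quad(0,f,\omega-2f)
\]
lie in $\overline\Omega_B$. For $0<r<1$, so does the point
\[
Q_r=\big(rg,\ (1-r)f-rg,\ \omega-2f'\big),\qquad f'=f-r(f-g/2)<f .
\]
When $r$ is small, $Q_r$ satisfies the inequalities in rules (ii) and (i). Thus $Q_r$ and $\sigma Q_r$ lie in $\overline\Omega_A$. Their midpoint is $(0,f',\omega-2f')$, which contradicts the minimality of $f$. \qed

\subsection{Proof of Proposition \ref{prop:outer}}
Put $\kappa_0=\omega-\frac34$ and $f=f_{\omega'}=\frac34-\frac3{16\kappa_0}$, so that $\frac12<f\le\frac35$. By hypothesis and \eqref{eq:startA}, the point $(0,\frac38+\eps,\kappa_0)$ lies in $\Omega_A$. Let $|\Re a|$ be small in terms of $\eps$, and let $\Re c\ge f$. We suppress powers of $2+|a|+|c|$.

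Restrict to $K\le l<2K$ and put $Y=K^{8\kappa_0/3}$. By Cauchy's theorem,
\[
(\cP A_l)(a,c)=\frac1{2\pi i}\Big(\int_{\Re u=6}-\int_{\Re(c+u)=3/8+\eps}\Big)(\cP A_l)(a,c+u)\,Y^ue^{u^2}\frac{du}u .
\]
As a vector in $l$, the second integral has norm $O(Y^{3/8+\eps-f}K^{\kappa_0})$.

In the first integral we expand the Dirichlet series. This inserts into the sum over $d$ a weight that is independent of $l$ and is $O((1+|d|/Y)^{-1})$. By Lemma \ref{lem:LS}, with $D$ running over powers of two, its norm is
\[
\ll\sum_D(DK)^\eps D^{1/4-f}(D+K)^{1/2}(1+D/Y)^{-1}\ll K^{O(\eps)}\big(Y^{3/4-f}+K^{1/2}\big).
\]
Our choices give $Y^{3/8-f}K^{\kappa_0}=Y^{3/4-f}=K^{1/2}$. Summing over dyadic $K$, we see that $\mathbf A$ is tame for small $|a|$, $c>f$ and $\kappa>\frac12+O(\eps)$. Hence $(0,f,\frac12)\in\overline\Omega_A$, as required. \qed

This completes the proofs of Theorems \ref{thm:cont} and \ref{thm:main}.

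\section{Computing the main terms}\label{sec:res}
\subsection{The first main term}
For a function $h$ on $\{0,\pm1\}$ put $\mathbb E_p[h]=(1-p^{-1})(h^++h(0)/p)$. For $a>\frac12$ the coefficients of the Dirichlet series $A_l$ are bounded and are given by uniformly convergent Euler products. Its residue at $w=1$ is their mean value:
\begin{equation}\label{eq:res1}
\Res_{c=1/2}A_l(a,c)=\delta_\cC\prod_p\mathbb E_p\Big[\frac{\phi_{v_p(l)}(\chi)}{\Lambda(\chi p^{-s})}\Big].
\end{equation}
With $x=p^{-2s}$, the factor at $p\nmid l$ is $(1-p^{-1})(\sE(x)+p^{-1})$. Moreover
\[
\sE(x)/L_p(2s,\sym^2\Pi)=(1+\bar\lambda x)\widetilde\Lambda(x)=1+O(\alpha_p^2|x|^2).
\]
So the product is $L^S(2s,\sym^2\Pi)$ times a product that converges absolutely for $a>-\frac18$. The partial symmetric square $L$-function is holomorphic away from $0$ and $1$ \cite{PPS,T}. By \eqref{eq:final}, formula \eqref{eq:res1} persists in this regularized form for small $|a|$.

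Let $r_\cC(a)$ denote \eqref{eq:res1} with $l=1$. By \eqref{eq:sigma}, the first main term of $\sum_{d\in\cC}L(\frac12,d)\Phi(|d|/X)$ is
\[
\lim_{a\to0}\Big(r_\cC(a)\widetilde\Phi(1)X+\Gamma_\cC(\tfrac12+a)\,\widetilde r_\cC(-a)\widetilde\Phi(1-3a)X^{1-3a}\Big).
\]
This determines $P$.

\subsection{The second polar line}
Now let $\Pi$ have level one, so that $S=\{2\}$. For odd squarefree $b$ put
\[
Z=\sumstar_{(d,2)=1}\frac{L(s,\Pi\otimes\chi_{8d})}{d^w},\qquad
Z_b=\sum_{m>0\text{ odd}}\ \sum_{(n,b)=1}\leg{2m}n\frac{\lambda(n)}{n^sm^w}.
\]
Then
\begin{equation}\label{eq:Mobius}
Z=\sum_b\mu(b)b^{-2w}Z_b .
\end{equation}
The condition $(n,b)=1$ inserts the factor $\Lambda(\chi t)=\sum_k\nu_k\phi_k$ at each $p\mid b$. So $Z_b$ is a finite combination of the $B_l$, and \eqref{eq:Mobius} is the expansion given by the matrices $I-yJ$. The estimates of Section \ref{sec:sieve} show that, after multiplication by $\cP$, it converges locally uniformly over $\Omega_B\cap\cU_1$.

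Put $s'=s+w-\frac12=\frac12+a'$ and $w'=1-w$. The $m$-sum in $Z_b$ has period $2n$ and transform $(-1)^k\epsilon_nG_k(n)$. Thus \eqref{eq:Hurwitz} gives
\begin{equation}\label{eq:Zb}
Z_b=\frac{\Gamma(w')}{2^w(2\pi)^{w'}}\sum_{k\ne0}\frac{(-1)^k}{|k|^{w'}}
\Big(\cos\frac{\pi w'}2+\sgn(k)\sin\frac{\pi w'}2\Big)\sum_{(n,b)=1}\frac{\lambda(n)G_k(n)}{n^{s'+1/2}} .
\end{equation}
As in Section \ref{sec:dual}, the right side expands in the $A_l$ at $(s',w')$. The local function is \eqref{eq:h0} for $p\nmid b$, and is $\Lambda(\chi t)/(1-y)$ for $p\mid b$. From here on, $t,y,x$ are formed from $(s',w')$.

We take residues in $w$ along the line $2c+3a=\frac12$, which is the line $w'+3a'=1$. We parametrize it by $a'$, so that the central point is $a'=\frac14$. Put
\[
z=p^{-1+2a'},\qquad v=p^{-2a'},\qquad u=zv=p^{-1}.
\]
On the line we have $t^2=uv$, $x=z^2$, $y=z^2/v$ and $p^{-2w}=v^3$. Define
\begin{gather*}
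\Delta=(1+\lambda z)^2-z(\bar\lambda+z)^2,\qquad
N=(1-u)(1+u+u^2+\bar\lambda uv+\lambda z-|\lambda|^2u),\\
tN'=u(1+\bar\lambda uv)(\bar\lambda+z)-uv(\lambda+uv)(1+\lambda z).
\end{gather*}
Then
\[
\frac{\Lambda(\pm t)}{\widetilde\Lambda(\pm p^{s'-1})}=\frac{N\pm N'}\Delta,\qquad
L_p(1-2a',\sym^2\widetilde\Pi)^{-1}=\Delta\Lambda(z).
\]

Take $\Re a'$ small and positive. By \eqref{eq:final}, $(a',\frac12-3a',\frac35)$ lies in $\Omega_A\cap\cU_2$. We may therefore take residues in \eqref{eq:Zb} term by term, using \eqref{eq:sigma} and \eqref{eq:res1}. The sum over $l$ recombines into an Euler product, because $m_{00}-1$, $m_{01}$ and $m_{02}$ are absolutely summable over $p$. We obtain
\begin{equation}\label{eq:res2}
\Res Z_b=\tfrac12\,G_\infty G_2\,\zeta^S(2w')L^S(1-2a',\sym^2\widetilde\Pi)\prod_{p\nmid b}r_p\prod_{p\mid b}r'_p .
\end{equation}
The factor $\frac12$ arises because $w'+3a'-1=2c+3a-\frac12$. The other factors are
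\begin{align*}
G_\infty&=\frac{\Gamma(w')}{2^w(2\pi)^{w'}}\sum_\pm\Big(\cos\frac{\pi w'}2\pm\sin\frac{\pi w'}2\Big)\gamma_\pm(s'),\\
G_2&=\frac{(2y-1)(N/\Delta+v^3)+v^3}{4(1-y)}\qquad(\text{with }p=2),\\
r_p&=(1-u)(1-y)\Lambda(z)\big\{NU+tN'\sO+u\Delta U-v^3\Delta(\sE-1)\big\},\\
r'_p&=(1-u)\Lambda(z)(N+u\Delta).
\end{align*}
To find $G_2$, write $k=4^jdb_1^2$ with $d$ squarefree and $b_1$ odd. The sum over $j$ is $(2y-1)/(1-y)$ for odd $d$, and $1/(1-y)$ for even $d$. The classes $d\equiv1,5\pmod8$ each have density $\frac18$ and contribute $(N\pm N')/\Delta$ to $\Gamma_\cC$. The conditions $d\equiv3$ and $d\equiv2\pmod4$ each have density $\frac14$ and contribute $4^{-3a'}=v^3$.

\subsection{Simplifying the Euler product}
The braces in $r_p$, multiplied by $1-y$, equal $uN+v^3\Delta+K_1\sE+K_2z\sO$, where
\[
K_1=(1-u)N+(u-v^3)\Delta,\qquad K_2=(1-y)tN'/z .
\]
Multiplying out gives
\[
K_1-K_2=(1-u)\Lambda(-z)\widetilde\Lambda(v).
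\]
By \eqref{eq:EO} we have $\sE\pm z\sO=1/\Lambda(\pm z)$. Hence all denominators cancel, and
\begin{equation}\label{eq:rp}
r_p=(1-u)\big\{N+u\Delta+(uN+v^3\Delta)(\Lambda(z)-1)-(1-u)z(\lambda+z^2)\widetilde\Lambda(v)\big\}.
\end{equation}
The terms $\lambda z-|\lambda|^2u$ of $N$ cancel against the last term. In the strip $0<\Re a'<\frac3{10}$ we have $\alpha_p|z|\le1$, and so
\[
r_p=1+O\big(\alpha_p^2u(|z|+|v|)+|z|^3\big),\qquad r'_p\ll1 .
\]
Thus $\prod r_p$ converges absolutely in that strip.

\subsection{Proof of Theorem \ref{thm:const}}\label{sec:end}
By \eqref{eq:final} and Section \ref{sec:sieve}, the point $(a,\frac14-\frac32a,\frac65)$ lies in $\Omega_B\cap\cU_1$ for small $a>0$. Since $\Omega_B$ is convex, \eqref{eq:res2} continues along the polar line to these points. There we may sum it over $b$ by \eqref{eq:Mobius}, which replaces the Euler product by $\prod_p(r_p-v^3r'_p)$. Since $\cP Z$ is holomorphic near $(a,c)=(0,\frac14)$, the limit as $a'\to\frac14$ is $C_\Pi$.

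In the limit $z=v=y=p^{-1/2}$, and direct multiplication gives
\begin{equation}\label{eq:factor}
\frac N{1+z}+z\Delta=(1+\xi z+z^2)\widetilde\Lambda(z).
\end{equation}
By \eqref{eq:rp} and \eqref{eq:factor},
\[
\frac{r_p-z^3r'_p}{1-z^2}=z^2(1-z^2)W_p+K_1-(1-z^2)z(\lambda+z^2)\widetilde\Lambda(z).
\]
Expanding the last two terms shows that $r_p-z^3r'_p=R_p$. At $p=2$ we have $2z^2=1$, and \eqref{eq:factor} gives
\[
G_2=\frac{W_2}{4\sqrt2\,(1-z)\Delta\Lambda(z)} .
\]
The denominator restores the Euler factors of $\zeta(\frac12)L(\frac12,\sym^2\widetilde\Pi)$ at $2$. Finally,
\[
G_\infty=\frac{\Gamma(\frac14)}{\sqrt2\,\pi^{1/4}}\Big(\gamma_+(\tfrac34)\cos\frac\pi8+\gamma_-(\tfrac34)\sin\frac\pi8\Big).
\]
This proves the formula for $C_\Pi$.

Now let $\Pi=\sym^2f$ with $f$ holomorphic. Then $L(s,\sym^2\Pi)=\zeta(s)L(s,\sym^4f)$. All the quadratic twists have root number $1$, and their gamma factors are positive at $\frac14$ and $\frac34$, so $\gamma_\pm(\frac34)>0$. Deligne's bound gives $-1\le\lambda\le3$, whence $W_p>0$. With $\Sigma=1+z+z^2\ge3z$, the remaining part of the braces in \eqref{eq:Rp} equals
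\[
(1-z)\big(\Sigma^2+2\lambda z^3\Sigma-\lambda^2z^3(2+z)\big).
\]
The second factor is concave in $\lambda$. It is at least $3z^2(1-z)$ at $\lambda=-1$, and at least $9z^2(1-z)^2$ at $\lambda=3$. So every $R_p$ is positive, and the last assertion follows. \qed

\begin{remark}
As a check, substitute the data of $\zeta(s)^3$ into Theorem \ref{thm:const}. For odd $p$ one finds
\[
R_p=(1-z)^5(1+z)(1+4z+11z^2+10z^3-11z^4+11z^6-4z^7-z^8).
\]
The remaining factors give $\frac9{256\pi}2^{1/4}(128\sqrt2-181)\Gamma(\frac14)^4\zeta(\frac12)^7$. This agrees with the residue in \cite[Theorem 1.1]{DW}.
\end{remark}

\end{document}
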